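\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\w}{\mathbf w}
\newcommand{\B}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\adj}{adj}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\begin{document}
\title[Multiples of a badly approximable number]{The continued fractions of the multiples of a badly approximable number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the multiples $n\alpha$ of a fixed badly approximable number $\alpha$. We show that their continued fractions approach the Gauss--Kuzmin law for almost all $n$, so that the Lagrange constant of $n\alpha$ tends to zero along a set of density one. We also construct an $\alpha$ for which it does not tend to zero along all integers, answering a question of Badziahin, Bugeaud, Einsiedler and Kleinbock.
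\end{abstract}
\maketitle

\section{Introduction}
In this paper we examine the continued fraction of $n\alpha$ as the integer $n$ varies, where $\alpha$ is a fixed badly approximable number, that is, an irrational number with bounded partial quotients. Every multiple $n\alpha$ is again badly approximable, so none of them has exactly the statistics of a random real number. One nevertheless expects multiplication by a large $n$ to scramble the partial quotients almost completely. For quadratic $\alpha$ this is a problem about closed geodesics. Aka and Shapira \cite{AS} obtained the Gauss--Kuzmin law in the limit when $n$ is composed of a fixed finite set of primes, and Aka \cite{A} obtained it for almost all $n$ under the generalized Riemann hypothesis. A general $\alpha$ has no periodicity, and much less is known.

The problem is also tied to the $p$-adic Littlewood conjecture of de Mathan and Teuli\'e \cite{MT}, through the Lagrange constant
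\[
c(\beta)=\liminf_{q\to\infty}\, q\min_{b\in\Z}|q\beta-b|.
\]
Answering a question of Boshernitzan, Einsiedler, Fishman and Shapira \cite{EFS} used measure rigidity to show that $\inf_n c(n\alpha)=0$ for every $\alpha$. Badziahin, Bugeaud, Einsiedler and Kleinbock \cite[Section 4]{BBEK} then asked whether $c(n\alpha)\to0$ as $n\to\infty$ for every badly approximable $\alpha$. A positive answer would imply the $p$-adic Littlewood conjecture. We show that the answer is negative, and that a much stronger statement holds for almost all $n$.

Let $\w$ be a finite word in the positive integers. Let $\mu$ be the Gauss measure $d\xi/((1+\xi)\log2)$ on $(0,1)$, and let $\mu(\w)$ be the measure of the set of $\xi$ whose expansion begins with $\w$. If $\beta=[a_0;a_1,a_2,\dots]$ has convergents $b_k/q_k$, let $K=K(\beta,X)$ be the largest $k$ with $q_k\le X$, and put
\[
D_\w(\beta,X)=\Big|\frac1K\#\{1\le k\le K: (a_k,a_{k+1},\dots)\text{ begins with }\w\}-\mu(\w)\Big|.
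\]

\begin{theorem}\label{thm:main}
For every badly approximable $\alpha$ and every word $\w$ we have
\[
\lim_{N\to\infty}\ \sup_{X\ge e^N}\ \frac1N\sum_{n\le N}D_\w(n\alpha,X)=0.
\]
\end{theorem}

\begin{corollary}\label{cor:main}
For every real $\alpha$ and every $\eps>0$, the set of $n$ with $c(n\alpha)\ge\eps$ has density zero.
\end{corollary}

Indeed, the set is empty unless $\alpha$ is badly approximable. If $\w$ is a single letter exceeding $1/\eps$, then $D_\w(n\alpha,X)\to\mu(\w)>0$ as $X\to\infty$ for each $n$ in the set.

\begin{theorem}\label{thm:example}
There exist an irrational $\alpha$ and a strictly increasing sequence $1=n_0\mid n_1\mid n_2\mid\cdots$ such that, for each $j$, all but finitely many partial quotients of $n_j\alpha$ are $1$ or $2$. In particular $c(n_j\alpha)\ge1/4$ for all $j$.
\end{theorem}

\noindent{\bf Remarks.}
\begin{itemize}
\item Theorem \ref{thm:main} needs some hypothesis on $\alpha$. If $a_k\to\infty$ and $k!\mid q_{2k}$ for all $k$, then the partial quotients of $n\alpha$ are eventually $a_{2k}/n$ and $na_{2k+1}$, and these tend to infinity.
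\item Theorem \ref{thm:example} shows that the average over $n$ cannot be removed. It does not contradict the conjectures of \cite{MT}, since the initial partial quotients of $n_j\alpha$ are not controlled.
\item The exceptional $n$ in Theorem \ref{thm:main} may depend on $X$. The proof needs $n$ to have many prime factors, and says nothing about prime $n$.
\end{itemize}

One would naturally try to average the geodesic rays attached to the $n\alpha$ and apply Lindenstrauss's measure classification \cite{L} to a limit. There are two obstacles. Few $n\le N$ are divisible by a high power of a given prime, so the average does not supply recurrence under a fixed Hecke operator. Also, mass may escape into the cusp.

We use a direct counting argument instead. As in K\'atai's work \cite{Ka}, the Tur\'an--Kubilius inequality lets us write $n=mp_J\cdots p_1$, with primes $p_j$ of rapidly increasing sizes. If many of the multiples $np_1$ of an integer $n$ have an atypical stretch of partial quotients, then certain sublattices attached to $n$ are confined to short lists. The main point is that these lists become shorter each time we pass to the next larger prime (Section \ref{sec:shrink}). Once they are very short, a commutator argument in the style of Bourgain and Lindenstrauss \cite{BL} shows that $m$ divides a value of a small binary quadratic form, which is rare. Theorem \ref{thm:example} is proved independently in Section \ref{sec:example}.

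\section{Notation}
Fix a badly approximable $\alpha$ and a word $\w$; implied constants may depend on both. Let $N$ be large. For $u=(x,b)\in\mathbb R^2$ and $t\ge0$, put
\[
x(u)=x,\qquad y(u)=x\alpha-b,\qquad |u|_t=\max\big(e^{-t}|x(u)|,\ e^{t}|y(u)|\big),
\]
so that $|\det(u,u')|\le2|u|_t|u'|_t$. Let $\Lambda_n=n\Z\times\Z$. Then $\Lambda_n/\Lambda_{nd}$ is cyclic of order $d$. The \emph{height} of $\Lambda_n$ is
\[
h_n(t)=n\big/\min_{0\ne u\in\Lambda_n}|u|_t^2\ \ge1.
\]
Since $d\Lambda_n\subset\Lambda_{nd}\subset\Lambda_n$ and $\alpha$ is badly approximable,
\begin{equation}\label{eq:height}
d^{-1}h_n(t)\le h_{nd}(t)\le d\,h_n(t),\qquad h_1(t)\ll1.
\end{equation}

Suppose $n\le N$ and $t>6\log N$. Let $n\alpha=[a_0;a_1,\dots]$ have convergents $b_k/q_k$, and put $u_k=(nq_k,b_k)\in\Lambda_n$. Define $t_k$ by $e^{2t_k}=x(u_{k+1})/|y(u_k)|$. As $\frac12<q_{k+1}|y(u_k)|<1$, we have
\begin{equation}\label{eq:tk}
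t_k=\log q_{k+1}+\tfrac12\log n+O(1),
\end{equation}
so an interval of length one contains $O(1)$ of the $t_k$. By the best approximation property, $u_k$ is a shortest vector of $\Lambda_n$ for $t\in[t_{k-1},t_k]$. On this interval $\log h_n(t)$ rises with slope $2$ and then falls with slope $-2$, and
\begin{equation}\label{eq:exc}
h_n(t_k)<2,\qquad t_k-t_{k-1}\le\log N+O(1).
\end{equation}

For $t\in(t_{k-1},t_k]$ put $\xi_n(t)=[0;a_{k+2},a_{k+3},\dots]$. Complete $e_1=u_k$ to a basis $e_1,e_2$ of $\Lambda_n$ with $|e_2|_t$ minimal, and call it the \emph{reduced basis}. With $h=h_n(t)$ we have
\begin{equation}\label{eq:reduced}
n^{-1/2}|z_1e_1+z_2e_2|_t\asymp\max\big(|z_1|h^{-1/2},\ |z_2|h^{1/2}\big).
\end{equation}
Since $e_2\in\pm u_{k-1}+\Z u_k$, we also have
\begin{equation}\label{eq:xi}
y(e_2)/y(e_1)\equiv\pm\xi_n(t)\pmod 1.
\end{equation}
Finally, the position of $\Lambda_{nR}$ inside $\Lambda_n$ at time $t$ is recorded by the subgroup
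\[
\lambda_n(R)=\{z\in\Z^2: z_1e_1+z_2e_2\in\Lambda_{nR}\}
\]
of index $R$. For squarefree $R$ it is the intersection of the $\lambda_n(p)$ with $p\mid R$. We write $\cP(P)$ for the set of primes in $(P,2P]$, where $P$ is always a power of two.

\section{Basic tools}
\subsection{Large deviations}
Given $\eps\in(0,1)$ and $C_0\ge1$, call $\xi\in(0,1)$ \emph{$\ell$-regular} if its $\ell$-th convergent has denominator at most $e^{C_0\ell}$, and the number of occurrences of $\w$ among its first $\ell$ partial quotients is within $\eps\ell$ of $\mu(\w)\ell$.

\begin{lemma}\label{lem:LD}
For each $\eps$ there are $C_0\ge1$ and $c_0\in(0,1)$ such that, for large $\ell$, the numbers that are not $\ell$-regular lie in a set $E_\ell$ made of $O(e^{2C_0\ell})$ intervals of total length at most $e^{-c_0\ell}$.
\end{lemma}
\begin{proof}
The partial quotients are $\psi$-mixing \cite[Chapter 1]{IK}. That is, $\mu(A\cap B)\le(1+\psi(g))\mu(A)\mu(B)$ if $A$ depends on $a_1,\dots,a_i$ and $B$ on $a_{i+g},a_{i+g+1},\dots$, where $\psi(1)<\infty$ and $\psi(g)\to0$. Split the positions into residue classes modulo a large $g$. In a class with $s$ positions, the centered count $Z$ of occurrences of $\w$ satisfies
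\[
\int e^{\pm\eps Z/4}\,d\mu\le\big((1+\psi(g-|\w|))e^{\eps^2/16}\big)^s.
\]
Hence $|Z|>\eps s/2$ on a set of exponentially small measure. Similarly $\int q_\ell^{1/2}d\mu\le\int\prod_{i\le\ell}(a_i+1)^{1/2}d\mu\le e^{O(\ell)}$, which handles the denominators when $C_0$ is large. The regular numbers form a union of intervals, each of length at least $\frac12e^{-2C_0\ell}$.
\end{proof}

\subsection{Lattice points}
A plane lattice with covolume $V$ and first minimum $\lambda$ has
\begin{equation}\label{eq:count}
\ll\rho^2/V+\rho/\lambda
\end{equation}
nonzero points of norm at most $\rho$. If the lattice has a basis of norm $O(\varrho)$, then a rectangle with sides $A$ and $B$ contains $\ll(A+\varrho)(B+\varrho)/V$ of its points.

\subsection{Prime factors}
Let $\mathcal S$ be a set of primes up to $M$, and let $\mathcal L=\sum_{p\in\mathcal S}1/p$. The Tur\'an--Kubilius inequality and the upper bound sieve state that
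\begin{gather}
\sum_{m\le M}\big(\#\{p\in\mathcal S:p\mid m\}-\mathcal L\big)^2\ll M\mathcal L,\label{eq:TK}\\
\#\{m\le M: p\nmid m\text{ for all }p\in\mathcal S\}\ll Me^{-\mathcal L}.\label{eq:sieve}
\end{gather}
For a real non-principal character $\chi$ of modulus at most $z$ we have \cite[Chapter 22]{Ko}
\begin{equation}\label{eq:chi}
\sum_{z<p\le M}\chi(p)/p\le O(1).
\end{equation}

\subsection{Strong approximation}
We use the following case of a theorem of Weisfeiler \cite{W} and Nori \cite{N}.
\begin{lemma}\label{lem:SA}
If $\Gamma\subset SL_2(\Z)$ is a Zariski dense subgroup, there is an $m_0$ such that for every multiple $m$ of $m_0$, the image of $\Gamma$ in $SL_2(\Z/m\Z)$ contains all matrices congruent to the identity modulo $m_0$.
\end{lemma}

\section{Exceptional times and integers}
Fix a small $\gamma>0$ and $0<\eta\le\gamma$. A \emph{window} is an interval $(3i\log N,3(i+1)\log N]$ with $i\ge2$ an integer. We call it \emph{ordinary} if the following holds for every $t$ in the window and every $P\in[N^\eta,N]$: whenever $u\in\Z^2$ is primitive and $|u|_t\le N^4$, the integer $x(u)$ has fewer than $P^{3/4}$ prime factors in $\cP(P)$. Note that $x(u)\ne0$ here.

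\begin{lemma}\label{lem:ordinary}
If $T\ge N$, the number of windows in $[0,T]$ that are not ordinary is $O(TN^{-\eta/12})$.
\end{lemma}
\begin{proof}
Fix $P$ and a time interval of length $P^{1/3}$, and consider the vectors that violate the condition at some time in this interval. Two of them, $u\ne\pm u'$, satisfy $0<|\det(u,u')|\le2N^8\exp(P^{1/3})$. Thus $x(u)$ and $x(u')$ share at most $P^{1/3}$ primes of $\cP(P)$. If there were $s=\lceil2P^{1/4}\rceil$ such vectors up to sign, they would involve at least $sP^{3/4}-s^2P^{1/3}>P$ primes, which is impossible. Each vector affects $O(1)$ windows, because $|x(u)y(u)|\gg1$. So $P$ accounts for $O(TP^{-1/12})$ windows, and we sum over $P$.
\end{proof}

Let $f_1,f_2$ be the reduced basis of $\Lambda_1$ at time $t$, and let $v_t=(x(f_1),x(f_2))$, a primitive row vector. Call $m$ \emph{special at time $t$} if $m\mid F(v_t)$ for some nonzero integral binary quadratic form $F$ with coefficients at most $N^{15\gamma}$ in absolute value.

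\begin{lemma}\label{lem:special}
Let $N^{1/2}\le M\le N$, with $N$ large in terms of $\gamma$. The number of $m\le M$ that are special at some time in a given ordinary window is $O(M/\log(1/\gamma))$.
\end{lemma}
\begin{proof}
Put $\nu=\gamma^{1/4}$. By \eqref{eq:TK} we may suppose that $m$ has three distinct prime factors exceeding $N^\nu$. Cut the window into $O(1/\nu)$ pieces of length at most $(\nu/20)\log N$.

Suppose first that $F$ is reducible over $\mathbb Q$. Then two of these primes, $p$ and $p'$, divide the value of the same linear factor. So $pp'\mid x(u)$ for a primitive $u$ with $|u|_t\ll N^{15\gamma}$. Two such vectors from the same piece have determinant less than $N^\nu$ in absolute value. Hence $p$ and the piece determine $u$ up to sign. As the window is ordinary, the sum of $1/p'$ over the possible $p'$ is then $O(N^{-\nu/4})$. This case contributes $o(M)$.

Now suppose that $F$ is irreducible. The forms from one piece can all be written in a single basis, with coefficients $O(N^{15\gamma+\nu/10})$. The resultant of two of them is less than $N^\nu$ in absolute value. If a prime $p>N^\nu$ divides both values, the resultant vanishes and the forms are proportional. Thus $p$ allows only $O(1/\nu)$ splitting fields for $F$. Let $\chi$ be the character of one of them; its modulus is at most $N^{31\gamma}$.

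Every prime factor of $m$ exceeding $N^{31\gamma}$ has $\chi=1$, and $M/p>N^\nu$. By \eqref{eq:sieve} and \eqref{eq:chi}, there are $\ll(\gamma/\nu)^{1/2}M/p$ choices for $m/p$. Summing over $\chi$ and $p$ gives $O(M\nu^{1/2}\log(1/\nu))$, which is acceptable.
\end{proof}

\section{Initial reductions}
Fix $\eps$ as in Lemma \ref{lem:LD} and $\kappa\in(0,\frac12]$. Given $P_1,\dots,P_J$ and a time $t$, put
\[
\ell=\Big\lfloor\frac{\kappa\log P_1}{20C_0}\Big\rfloor,\qquad\delta=\frac1{\log N}.
\]
Let $\B_0$ be the set of $n\le N$ for which $\xi_n(t)$ is not $\ell$-regular. For $1\le j\le J$, let $\B_j$ be the set of $n$ such that $np\in\B_{j-1}$ for at least $\delta|\cP(P_j)|$ primes $p\in\cP(P_j)$. For $j=1$ we require in addition that $h_n(t)\le P_1^{1-\kappa}$. By \eqref{eq:height},
\begin{equation}\label{eq:Bheight}
h_n(t)\le(2P_1)\cdots(2P_j)\qquad(n\in\B_j,\ j\ge1).
\end{equation}
Sections \ref{sec:first}--\ref{sec:final} are devoted to the following statement.

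\begin{theorem}\label{thm:core}
Given $\eps,\kappa,\gamma$, there are $J$ and $G\ge10$ with the following property. Let $0<\eta\le\gamma$, let $N$ be large in terms of all these parameters, and suppose that
\[
P_1\ge N^\eta,\qquad P_{j+1}\ge P_j^G\quad(j<J),\qquad N\ge P_J^G.
\]
If $t$ lies in an ordinary window, then fewer than $\delta N/(P_1\cdots P_J)$ elements of $\B_J$ fail to be special at time $t$.
\end{theorem}

\begin{proof}[Deduction of Theorem \ref{thm:main}]
Let $\mathcal L$ be large, and define intervals $I_j=(N^{\eta_j},N^{\eta_j'}]$ by
\[
\eta_J'=1/(2G),\qquad\eta_j'=e^{\mathcal L}\eta_j,\qquad\eta_{j+1}=2G\eta_j'.
\]
Put $\eta=\min(\eta_1/2,\gamma)$. Choose $(m,p_1,\dots,p_J)$ uniformly among the tuples with primes $p_j\in I_j$ and $n=mp_1\cdots p_J\le N$. Define $P_j$ by $p_j\in\cP(P_j)$.

By \eqref{eq:TK}, all but $O(J^3N/\mathcal L)$ integers up to $N$ have at least $(1-\frac1{2J})\sum_{p\in I_j}1/p$ prime factors in every $I_j$. Taking $\mathcal L$ large enough, we get
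\begin{equation}\label{eq:transfer}
|\mathcal A|/N\le\gamma+2\,\mathbb P(n\in\mathcal A)\qquad\text{for every }\mathcal A\subset\{1,\dots,N\}.
\end{equation}

Let $\mathcal E(t)$ be the event that $m$ is not special at time $t$, that $h_{n/p_1}(t)\le P_1^{1-\kappa}$, and that $\xi_n(t)$ is not $\ell$-regular. If it occurs, then either $m\in\B_J$, or for some $j$ we have $mp_J\cdots p_{j+1}\notin\B_j$ and $mp_J\cdots p_j\in\B_{j-1}$. For $t$ in an ordinary window and given $P_1,\dots,P_J$, Theorem \ref{thm:core} and the definition of $\B_j$ allow at most $(J+1)\delta N\prod_j|\cP(P_j)|/P_j$ such tuples. Summing over the $P_j$ gives
\begin{equation}\label{eq:E}
\mathbb P(\mathcal E(t))=o(1)\qquad(N\to\infty).
\end{equation}
Write $T=\log X\ge N$, $K=K(n\alpha,X)$ and $D=D_\w(n\alpha,X)$, noting that $K\ll T$. We bound $KD$ from above and $K$ from below.

\emph{Upper bound.} Call $k\le K$ \emph{deviant} if the number of occurrences of $\w$ in $(a_{k+2},\dots,a_{k+\ell+1})$ differs from $\mu(\w)\ell$ by more than $2\eps\ell$. Summing over $k$ shows that
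\[
KD\le2\eps K+\#\{\text{deviant }k\}+o(T).
\]
If $k$ is deviant, $t>6\log N$ and $|t-t_k|\le1$, then $\xi_n(t)$ is not $\ell$-regular. Also $h_n(t)\le2e^2$, so $h_{n/p_1}(t)\le30P_1$. Up to a constant factor and an error $O(\log N)$, the number of deviant $k$ is therefore at most the measure of the set of $t\le T$ for which one of the following holds:
\begin{itemize}
\item the window containing $t$ is not ordinary;
\item $m$ is special at time $t$;
\item $\mathcal E(t)$ occurs;
\item $P_1^{1-\kappa}<h_{n/p_1}(t)\le30P_1$.
\end{itemize}
For the last condition, consider the intervals $[t_{k-1},t_k]$ attached to $n/p_1$. One in which it holds somewhere has length at least $\frac12\log P_1-1$, and the condition holds there on a set of measure at most $\kappa\log P_1+O(1)$. Using Lemmas \ref{lem:ordinary} and \ref{lem:special} and \eqref{eq:E} for the other conditions, we obtain
\begin{equation}\label{eq:upper}
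\mathbb E(KD)\ll\big(\eps+\kappa+1/\log(1/\gamma)+o(1)\big)T,
\end{equation}
with an implied constant independent of $\eps,\kappa,\gamma$.

\emph{Lower bound.} Call a window \emph{productive} if $\xi_n(t)$ is $\ell$-regular for some $t$ in it. By \eqref{eq:exc}, each window contains an interval of length $\frac15\log P_1$ on which $h_{n/p_1}\le P_1^{1/2}$. If an ordinary window is not productive, then either $m$ is special at some time in it, or $\mathcal E(t)$ holds on a proportion at least $\eta/15$ of it. This has probability $O(1/\log(1/\gamma))$ for large $N$. Hence, outside an event of probability $O(1/\log(1/\gamma))$, at least half of the windows in $[0,T]$ are productive.

If $\xi_n(t)$ is $\ell$-regular and $t\in(t_{k-1},t_k]$, then $q_{k+\ell+1}\le2e^{C_0\ell}q_{k+1}$. By \eqref{eq:tk} and \eqref{eq:exc}, there are then $\ell$ indices $i$ with $\log q_i=t+O(\log N)$. Thus outside the same event,
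\begin{equation}\label{eq:lower}
K\gg\ell\,T/\log N\gg_{\eps,\kappa,\gamma}T.
\end{equation}

Now let $\zeta>0$. By \eqref{eq:lower} and \eqref{eq:transfer} with $\gamma$ small, there is $c_1>0$ such that $K\ge c_1T$ for all but $\zeta N$ integers $n\le N$. Next apply \eqref{eq:upper} and \eqref{eq:transfer} with new values of $\eps,\kappa,\gamma$, small in terms of $\zeta$ and $c_1$. This gives $KD\le\zeta c_1T$ for all but $\zeta N$ integers. So $D\le\zeta$ with at most $2\zeta N$ exceptions, and always $D\le1$.
\end{proof}

\section{The first family of lists}\label{sec:first}
Until the end of Section \ref{sec:final} we fix $\eps,\kappa,\gamma$ and a time $t$ in an ordinary window, which we drop from the notation. Here $o(1)$ denotes a quantity that is as small as we please when $G$ is large and $N$ is large in terms of $G$ and $\eta$, uniformly in everything else. For example $P_j=P_{j+1}^{o(1)}$ and $\delta=P_1^{-o(1)}$. The number $J$ of steps will not depend on $G$.

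A \emph{list} at level $j$ assigns to each $p\in\cP(P_j)$ a set $S_p$ of subgroups of $\Z^2$ of index $p$. Its \emph{width} is $\max_p|S_p|$. It \emph{catches} $n$ if $\lambda_n(p)\in S_p$ for at least $P_j^{1-o(1)}$ primes $p$. We say that level $j$ has \emph{exponent} $\sigma$ if there is a family of $P_j^{O(1)}$ lists of width at most $P_j^{\sigma+o(1)}$ such that each $n\in\B_j$ is caught by one of them. In place of the width condition it suffices to check that
\begin{equation}\label{eq:total}
\sum_p|S_p|\le P_j^{1+\sigma+o(1)},
\end{equation}
since we may then replace the few overly large $S_p$ by the empty set.

\begin{lemma}\label{lem:first}
Level $1$ has exponent $\sigma_1=1-c_0\kappa/(80C_0)$.
\end{lemma}
\begin{proof}
Write $P=P_1$, $\varrho=P^{(1-\kappa)/2}$ and $H=e^{c_0\ell/2}$. For $n\in\B_1$, let $A$ be the matrix that sends $z$ to $n^{-1/2}(e^{-t}x(u),e^ty(u))$, where $u=z_1e_1+z_2e_2$. It has determinant $\pm1$ and entries $O(\varrho)$. Let $\pi(z)$ be the second coordinate of $Az$, and let $|\cdot|$ be the maximum norm.

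Suppose $np\in\B_0$, and let $z,z'\in\Z^2$ be the coordinates of the reduced basis of $\Lambda_{np}$. They generate $\lambda_n(p)$, and
\[
|Az|=(p/h_{np})^{1/2}\le(2P)^{1/2},\qquad|Az'|\ll(p\,h_{np})^{1/2}.
\]

If $|\pi(z)|\le(2P/H)^{1/2}$, there are $O(PH^{-1/2})$ choices for $z$. A nonzero vector of $pA\Z^2$ has norm at least $P^{(1+\kappa)/2}$, so $z\notin p\Z^2$. Hence $z$ and $p$ determine $\lambda_n(p)$, and this case gives $O(P^2H^{-1/2})$ subgroups.

Otherwise $h_{np}<H$, so $|Az'|\ll(PH)^{1/2}$. There are $O(P)$ choices for $z$. By \eqref{eq:xi} we have $\pi(z')\in\pi(z)(\pm E_\ell+\Z)$. So $Az'$ lies in $O(He^{2C_0\ell})$ strips, of length $O((PH)^{1/2})$ and total width $O((PH)^{1/2}e^{-c_0\ell})$. The number of $z'$ is therefore
\[
\ll PHe^{-c_0\ell}+(PH)^{1/2}He^{2C_0\ell}\varrho\ll P/H.
\]

In all we have $O(P^2H^{-1/2})=O(P^{1+\sigma_1})$ subgroups. Divide the matrices $A$ into $P^{O(1)}$ classes, within which the entries agree up to $P^{-10}$. The vectors counted above have entries $O(P^2)$. Varying $A$ within a class therefore moves all points and strips by less than $\varrho$, and the same count covers the whole class. Each class gives one list satisfying \eqref{eq:total}.
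\end{proof}

\section{Shrinking the lists}\label{sec:shrink}
Suppose that level $j$ has exponent $\sigma$. For a squarefree product $R$ of primes in $\cP(P_j)$, let $S(R)$ be the set of subgroups $\bigcap_{p\mid R}\lambda_p$, where the $\lambda_p\in S_p$ are all taken from one list of the family. If $R\ge P_j^G$, the number of lists is $R^{o(1)}$, and so
\begin{equation}\label{eq:SR}
|S(R)|\le R^{\sigma+o(1)}.
\end{equation}
We first select a modulus that serves many multiples of $n$ at once.

\begin{lemma}\label{lem:select}
Fix $\theta\in[1,5]$ and $\tau\in(0,\frac1{10})$. Let $P_j^G\le Y\le N$, and let $\mathcal D$ be a set of at least $Y^{1-o(1)}$ integers $d\le2Y$ with $nd\in\B_j$. Then there is a squarefree product $R=Y^{\theta+o(1)}\ge Y$ of primes in $\cP(P_j)$ such that:
\begin{enumerate}
\item[(a)] $(d,R)=1$ and $\lambda_{nd}(R)\in S(R)$ for at least $Y^{1-o(1)}$ elements $d\in\mathcal D$;
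\item[(b)] if $r\mid R$, $r\ge Y^\tau$, and $u\in\Lambda_{nr}$ is primitive in $\Lambda_n$, then $|u|_t^2>nrY^{-2\tau}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $R$ be the product of $s=\lceil\theta\log Y/\log P_j\rceil=O(1/\eta)$ independent uniform primes in $\cP(P_j)$. Fix $d\in\mathcal D$ and a list catching $nd$. With probability at least $P_j^{-o(1)s}=Y^{-o(1)}$, the primes are distinct, do not divide $d$, and all satisfy $\lambda_{nd}(p)\in S_p$. Averaging over $d$, we find that $R$ is squarefree and satisfies (a) with probability at least $Y^{-o(1)}$.

To bound the probability that (b) fails, fix which of the $s$ primes make up $r$. Set aside $s_0=\lfloor\tau\log Y/\log2P_j\rfloor$ of them, and condition on the product $r_0$ of the others. As $r\le r_0Y^\tau$, an offending $u$ lies in $\Lambda_{nr_0}$ and has $|u|_t^2\le nr_0Y^{-\tau}$. Two such vectors have determinant less than $nr_0$ in absolute value, so they are parallel. Thus $r_0$ determines $u$ up to sign.

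We have $|u|_t\le N^4$, and $u$ is a primitive vector of $\Z^2$ times a divisor of $n$. As the window is ordinary, each prime that was set aside divides $x(u)$ with probability at most $P_j^{-1/4+o(1)}$. Hence (b) fails with probability at most $2^sY^{-\tau/4+o(1)}$, which is less than the probability of (a).
\end{proof}

\begin{lemma}\label{lem:shrink}
Let $\tau=\gamma(1-\sigma_1)/16$. If level $j<J$ has exponent $\sigma\le\sigma_1$, then level $j+1$ has exponent $\max(\gamma,\sigma-8\tau)$.
\end{lemma}
\begin{proof}
Let $Y=P_{j+1}$ and $n\in\B_{j+1}$. Apply Lemma \ref{lem:select} with $\theta=1+\gamma$ to the set of $p\in\cP(Y)$ with $np\in\B_j$. Put $\|u\|=n^{-1/2}|u|_t$ and $\rho=Y^{1/2+2\tau}$, and let $H$ be a power of two with $H\asymp h_n$.

Let $\mathcal N$ be the set of pairs $z,z'\in\Z^2$ in the box $|z_1|\le\rho H^{1/2}$, $|z_2|\le\rho H^{-1/2}$ such that, for some $\lambda\in S(R)$,
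\begin{equation}\label{eq:pairs}
iz+i'z'\in\lambda_n(R)\qquad\text{for all }(i,i')\in\lambda.
\end{equation}
Form a list by letting $S_p$ consist of the subgroups of index $p$ generated by a pair in $\mathcal N$. It depends only on $H$, $R$ and $\lambda_n(R)$, so $Y^{O(1)}$ lists arise as $n$ varies.

This list catches $n$. Indeed, let $p$ be as in (a). By \eqref{eq:Bheight} we have $h_{np}=Y^{o(1)}$, so the reduced basis of $\Lambda_{np}$ has $\|\cdot\|\le Y^{1/2+o(1)}$. By \eqref{eq:reduced} its coordinates lie in the box, and they satisfy \eqref{eq:pairs} with $\lambda=\lambda_{np}(R)$.

It remains to bound $|\mathcal N|$. We regard $z,z'$ as vectors of $\Lambda_n$ with $\|\cdot\|\ll\rho$. Under the pairing $\det(v,u)/n$, the lattice dual to $\Lambda_{nr}$ is $r^{-1}\Lambda_{nr}$. For a given $\lambda$, the solutions of \eqref{eq:pairs} form a sublattice of index $R$ in $\Lambda_n^2$. Its dual consists of the pairs $(v,v')\in(R^{-1}\Lambda_{nR})^2$ whose class in
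\[
(R^{-1}\Lambda_{nR}/\Lambda_n)^2\cong(\Z/R\Z)^2
\]
lies in $\lambda/R\Z^2$. Apply Poisson summation, using a majorant whose Fourier transform has compact support. The number of solutions is $\ll\rho^4/R$ times the number of dual pairs with $\|v\|,\|v'\|\le1/\rho$.

Now sum over $\lambda\in S(R)$. The zero pair occurs $|S(R)|$ times. A nonzero pair whose class has order $r$ lies in $(r^{-1}\Lambda_{nr})^2$, and occurs for at most $\prod_{p\mid R/r}(p+1)\ll R/r$ subgroups $\lambda$. Therefore
\begin{equation}\label{eq:poisson}
|\mathcal N|\ll\frac{\rho^4}{R}\Big(|S(R)|+\sum_{r\mid R}\frac Rr\,V_r^2\Big),\qquad V_r=\#\{0\ne v\in\Lambda_{nr}:\|v\|\le r/\rho\}.
\end{equation}

Suppose $V_r>0$. Write a shortest vector of $\Lambda_{nr}$ as $v=eu$, with $e\ge1$ and $u$ primitive in $\Lambda_n$. Then $e$ is the order of $u$ in $\Lambda_n/\Lambda_{nr}$, so $e\mid r$ and $u\in\Lambda_{nr/e}$. Since $h_n\le Y^{1+o(1)}$ by \eqref{eq:Bheight},
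\[
r/e\ge\rho\|u\|\ge\rho h_n^{-1/2}\ge Y^\tau.
\]
Property (b) now gives $\|v\|^2>rY^{-2\tau}$. By \eqref{eq:count}, $V_r\ll r/\rho^2+r^{1/2}Y^\tau/\rho$. Inserting this and \eqref{eq:SR} into \eqref{eq:poisson}, and using $6\tau\le\gamma$, we get
\[
|\mathcal N|\le Y^{o(1)}\big(\rho^4R^{\sigma-1}+R+\rho^2Y^{2\tau}\big)\le Y^{1+o(1)}\big(Y^{\sigma+8\tau-\gamma(1-\sigma)}+Y^\gamma\big).
\]
As $\gamma(1-\sigma)\ge16\tau$, this is \eqref{eq:total} with the stated exponent.
\end{proof}

We take $J=1+\lceil1/(8\tau)\rceil$. By Lemmas \ref{lem:first} and \ref{lem:shrink}, level $J$ has exponent $\gamma$.

\section{Final step: commuting matrices}\label{sec:final}
\begin{proof}[Proof of Theorem \ref{thm:core}]
Suppose that the set $\mathcal D$ of non-special elements of $\B_J$ has at least $\delta N/(P_1\cdots P_J)=N^{1-o(1)}$ elements. Apply Lemma \ref{lem:select} with $j=J$, $n=1$, $Y=N$, $\theta=5$ and $\tau=1/20$. By \eqref{eq:SR}, $|S(R)|\le N^{5\gamma+o(1)}$. So there is a set $\mathcal M\subset\mathcal D$ of at least $N^{1-6\gamma}$ integers, all coprime to $R$, on which $\lambda_m(R)$ is constant.

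Let $g_m$ be the matrix whose columns express the reduced basis of $\Lambda_m$ in the basis $f_1,f_2$. By \eqref{eq:Bheight} its entries are at most $N^{1/2+o(1)}$. With $v=v_t$ we have
\[
|\det g_m|=m,\qquad vg_m\equiv0\pmod m,
\]
and $\lambda_m(R)$ is the kernel of $vg_m$ modulo $R$. Hence the rows $vg_m$ with $m\in\mathcal M$ are proportional modulo $R$. Fix $m_1\in\mathcal M$. Then $v$ is a left eigenvector modulo $R$ of every $A_m=g_m\adj(g_{m_1})$, and so
\[
v(A_mA_{m'}-A_{m'}A_m)\equiv0\pmod R.
\]

The columns of this commutator thus represent vectors of $\Lambda_R$ of norm at most $N^{2+o(1)}$. Suppose one is nonzero, and write it as $eu$ with $e\ge1$ and $u$ primitive. Then $u\in\Lambda_r$ for $r=R/(R,e)\ge N^{3-o(1)}$, while
\[
|u|_t^2\le N^{4+o(1)}e^{-2}\le rN^{-1+o(1)}.
\]
This contradicts (b), so the $A_m$ commute.

Commuting $2\times2$ matrices span a space of dimension at most two. The $g_m$ therefore generate an additive group of rank at most two. It contains $N^{1-6\gamma}$ integer matrices of size at most $N^{1/2+o(1)}$. So the rank is exactly two, and the product of the successive minima is at most $N^{6\gamma+o(1)}$. Choose a basis $B_1,B_2$ with entries at most $N^{7\gamma}$, and for a row vector $z$ put
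\[
F(z)=\det(zB_1,zB_2).
\]
This quadratic form has coefficients at most $N^{15\gamma}$. It is nonzero, since otherwise each $g_mg_{m_1}^{-1}$ would be scalar and the rank would be one.

Write $g_m=i_1B_1+i_2B_2$. As $\Lambda_1/\Lambda_m$ is cyclic, $(i_1,i_2)=1$. From $i_1vB_1+i_2vB_2\equiv0\pmod m$ we deduce that $m$ divides both $i_1F(v)$ and $i_2F(v)$, and hence $F(v)$. So $m$ is special, a contradiction.
\end{proof}

\section{Exceptional multiples}\label{sec:example}
We now prove Theorem \ref{thm:example}. Identify a word $(a_1,\dots,a_{2k})$ in the letters $1,2$ with the matrix $\prod_i\left(\begin{smallmatrix}a_i&1\\1&0\end{smallmatrix}\right)\in SL_2(\Z)$. Transposing the matrix reverses the word.

Let $A,B$ be nonempty words such that $g=AB-BA$ is nonsingular. Let $\mathcal R(A,B)$ be the lattice spanned by the rows of the primitive integer matrix proportional to $g$. The quotient $\Z^2/\mathcal R(A,B)$ is cyclic, of order $n(A,B)$ say. If $U$ is another word, call $(U,A,B)$ \emph{admissible} if the bottom row of $U$ lies in $\mathcal R(A,B)$. The next lemma rests on the classical fact that $g$ conjugates both $A$ and $B$ to their inverses; see J{\o}rgensen \cite{J}.

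\begin{lemma}\label{lem:reverse}
Let $(U,A,B)$ be admissible, and let $\alpha$ have expansion $UX_1X_2\cdots$ with all $X_i\in\{A,B\}$. Then the expansion of $n(A,B)\alpha$ has the same tail as $X_1^{T}X_2^{T}\cdots$.
\end{lemma}
\begin{proof}
For $X\in\{A,B\}$, both $g$ and $gX$ have trace zero. Taking adjugates gives $gX=X^{-1}g$. So the primitive integer matrix $S$ proportional to $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)g$ satisfies $SX=X^TS$.

As a M\"obius map, $S$ sends the attracting fixed point of $A$ to that of $A^T$, and both points are positive. Apply $SX_1\cdots X_k=X_1^T\cdots X_k^TS$ to the first of them and let $k\to\infty$. We find that $SU^{-1}\alpha$ has expansion $X_1^TX_2^T\cdots$.

Put $n=n(A,B)$. The rows of $\left(\begin{smallmatrix}n&0\\0&1\end{smallmatrix}\right)U$ lie in $\mathcal R(A,B)$ and span a lattice of index $n$. This matrix therefore lies in $GL_2(\Z)S$. So $n\alpha$ is $GL_2(\Z)$-equivalent to $SU^{-1}\alpha$, and equivalent numbers have the same tail.
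\end{proof}

\begin{lemma}\label{lem:extend}
If $(U,A,B)$ is admissible, there are nonempty products $V,A',B'$ of $A$ and $B$ such that $(UV,A',B')$ is admissible and $n(A',B')$ is a proper multiple of $n(A,B)$.
\end{lemma}
\begin{proof}
The matrices $A,B$ are hyperbolic. They have no common eigenvector, since $g$ is nonsingular. So they generate a Zariski dense group. Take $m_0$ as in Lemma \ref{lem:SA}, enlarged to be a multiple of $6(\det g)^2$. Modulo any integer, the nonempty products of $A$ and $B$ give the whole image of this group.

Pick a prime $p\nmid m_0$. Choose products $A',B'$ congruent to $A,B$ modulo $m_0$, and congruent modulo $p$ to two upper triangular matrices that do not commute. Put $g'=A'B'-B'A'$. Then $g'\equiv g\pmod{m_0}$, so $g'g^{-1}\in GL_2(\Z_l)$ for every prime $l\mid m_0$. Thus $g'$ is nonsingular, and $\mathcal R(A',B')$ agrees with $\mathcal R(A,B)$ locally at these primes. Modulo $p$ the matrix $g'$ has rank one. Hence $n(A',B')=n(A,B)\,d$, with $(d,m_0)=1$ and $p\mid d$.

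The group $SL_2(\Z/d\Z)$ acts transitively on primitive rows. So we can choose a product $V$, congruent to the identity modulo $m_0$, such that the bottom row of $UV$ lies in $\mathcal R(A',B')+d\Z^2$. At the primes dividing $m_0$, the required condition on this row is inherited from $U$. So $(UV,A',B')$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Start with $U_0$ empty, $A_0=(1,1)$ and $B_0=(2,2)$. Here $g=\left(\begin{smallmatrix}0&-2\\2&0\end{smallmatrix}\right)$, so $n(A_0,B_0)=1$ and the triple is admissible. Lemma \ref{lem:extend} gives admissible triples $(U_j,A_j,B_j)$ with $U_{j+1}=U_jV_j$. Let $\alpha$ have expansion $V_0V_1V_2\cdots$, and put $n_j=n(A_j,B_j)$. For each $j$, the word $V_jV_{j+1}\cdots$ is an infinite product of $A_j$ and $B_j$. By Lemma \ref{lem:reverse}, the partial quotients of $n_j\alpha$ are eventually $1$ or $2$.
\end{proof}

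\end{document}
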